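\documentclass[12pt]{article}
\usepackage[textwidth=16cm,textheight=21.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}[section]
\newcommand{\Clique}{\ensuremath{{\sf Clique}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\F}{{\cal F}}

\begin{document}

\title{{\bf Exhaustive search for cliques in monotone complexity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the monotone formula size of the $k$-clique function up to a constant factor: it is $\Theta(n^k)$ for every fixed $k$. More generally, for all $k\ge 3$, a monotone formula with $L$ leaves which rejects every $(k-1)$-colorable graph accepts at most $ke^{k-1}L$ cliques of size $k$. For fixed $k$, listing all candidate cliques is therefore optimal up to a constant factor on every host graph.

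For monotone circuits we prove the lower bound $\Omega(n^k/(\log n)^{k-1})$. This improves the 1987 bound of Alon and Boppana by a factor of $\log n$, but it does not close the gap for circuits. The proof uses a version of the approximation method in which the approximators change while the negative input is gradually revealed.
\end{abstract}

\section{Introduction}

\noindent {\bf The clique function.} The function $\Clique_{n,k}$ receives a graph on $n$ vertices and decides whether it contains a clique with $k$ vertices. Trying all $k$-sets gives a monotone formula with $\binom k2\binom nk$ leaves. With negations one can do polynomially better, already for triangles, by fast matrix multiplication. Without negations the exponent $k$ cannot be lowered. Razborov \cite{R85} proved that, for fixed $k$, monotone circuits for $\Clique_{n,k}$ have size $\Omega(n^k/(\log n)^{2k})$. Alon and Boppana \cite{AB} improved this to
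\begin{equation}\label{e:ab}
\Omega\big(n^k/(\log n)^{k}\big).
\end{equation}
To our knowledge, (\ref{e:ab}) has remained the best bound for fixed $k$, both for circuits and for formulas. It is the bound used, for example, in the recent work \cite{CLSS}.
\bigskip

\noindent {\bf Approximation method.} Both proofs replace each gate by an approximator, which is a disjunction of short terms. Whenever $r$ terms form a sunflower, they are replaced by its core. The approximators are tested on two kinds of inputs: cliques, which should be accepted, and complete $(k-1)$-partite graphs given by random colorings, which should be rejected. Plucking a sunflower can create errors of the second kind. Keeping the terms short at an $\wedge$-gate can create errors of the first kind.
\bigskip

\noindent {\bf The logarithmic gap.} A sunflower with $r$ petals fails on a random coloring with probability $2^{-\Theta(r)}$. There are polynomially many sunflowers, so the union bound requires $r=\Omega(\log n)$. An approximator without such sunflowers can have about $r^a$ terms on $a$ vertices, and one $\wedge$-gate can then lose about $r^k$ cliques. This is where the denominator of (\ref{e:ab}) comes from.
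\bigskip

We ask whether this loss is real. Is exhaustive search optimal for monotone computation up to a constant factor? We answer the question for formulas and narrow the gap for circuits.

\subsection{Our contribution}

\subsubsection{Formulas: Exhaustive search is optimal}

\begin{theorem}[Monotone formula size of cliques, cf.\ Theorem \ref{t:form}]\label{t:iform}
For all $n\ge k\ge 3$, every monotone formula computing $\Clique_{n,k}$ has at least
$$\binom nk\Big/\big(ke^{k-1}\big)$$
leaves. In particular, for fixed $k$ the monotone formula size of $\Clique_{n,k}$ is $\Theta(n^k)$.
\end{theorem}

For triangles our lower and upper bounds differ asymptotically by a factor of $4$. The theorem also allows $k$ to grow. It gives size $\binom nk^{1-o(1)}$ whenever $k=o(n)$, and it determines the monotone depth up to an additive $O(k)$.

The proof does not need the formula to accept all cliques. Hence, if the input is a subgraph of an arbitrary fixed host graph, the monotone formula size of $k$-clique detection equals the number of $k$-cliques of the host, up to a factor depending only on $k$, cf.\ Corollary \ref{c:host}.

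\subsubsection{Circuits: One logarithm less}

\begin{theorem}[Monotone circuit size of cliques, cf.\ Theorem \ref{t:circ}]\label{t:icirc}
For every fixed $k\ge 3$, every monotone circuit computing $\Clique_{n,k}$ has $\Omega(n^k/(\log n)^{k-1})$ $\wedge$-gates.
\end{theorem}

For triangles this is $\Omega(n^3/\log^2 n)$. We do not obtain a tight bound for circuits: a factor of $(\log n)^{k-1}$ remains between Theorem \ref{t:icirc} and exhaustive search.

\subsubsection{Proof methods}

A formula partitions the pairs (clique, coloring) into rectangles, one for each leaf. We give each pair a signed weight with expectation $1$. The weight imitates a proper coloring of the clique with $k-1$ colors: no such coloring exists, but its marginals on all proper subsets of the clique do. Once an edge is known to be monochromatic, the weights of the cliques through that edge become orthogonal. The weights of $a$ cliques in one rectangle thus sum to about $\sqrt a$. After we subtract $1/2$ from each weight, every rectangle has weight bounded in terms of $k$, while the total weight is still half the number of cliques. No union bound over gates is involved.

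For circuits we keep sunflowers with $\Theta(\log n)$ petals, but we reveal the coloring one vertex at a time and update the approximators after each step. An approximator with many minimal terms on $a$ vertices is unstable, since revealing a vertex turns some of them into new terms on $a-1$ vertices. We show that a gate can acquire only $O(r^{a-1})$ such terms, in expectation, over the whole process. At a random time it therefore has $O(r^{a-1})$ minimal terms on $a$ vertices in expectation, rather than $O(r^a)$. We count the lost cliques at that time.

\subsection{Related work}

Most work on cliques after \cite{AB} concerns growing $k$. Circuit lower bounds of the form $n^{\Omega(k)}$ were proved for $k\le n^{1/3-o(1)}$ by Cavalar, Kumar and Rossman \cite{CKR}, and for $k\le n^{1/2-\epsilon}$ by de Rezende and Vinyals \cite{dRV}. Raz and Wigderson \cite{RW} proved the depth lower bound $\Omega(k)$ for $k\le n/2$. These results do not address the logarithmic factors in (\ref{e:ab}).

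The rectangle partition in Section \ref{s:form} is that of Karchmer and Wigderson \cite{KW}. Bounding its size by signed weights is linear programming duality, as in \cite{KKN,JK}. Dual solutions from proof complexity were turned into monotone lower bounds in \cite{GJW,PR}. The marginals we use are the usual Sherali--Adams solution of the pigeonhole principle, cf.\ \cite{DMR}, and we combine them through the Hoeffding decomposition \cite{H}. Our contribution here is the orthogonality estimate, which loses no factor depending on $n$.

Section \ref{s:circ} builds on the closed families of \cite{R85,AB} and on the sunflower lemma \cite{ER}. Exposing randomness in rounds and keeping the unexposed fragments of sets is familiar from \cite{ALWZ,PP}, and Rossman \cite{Ros} used additional random edges in a monotone lower bound for cliques. The new ingredient is the time average in Lemma \ref{l:time}.

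\subsection{Open problems}

\noindent {\bf Triangles.} Do monotone circuits for $\Clique_{n,3}$ have size $\Omega(n^3)$? Averaging over time saves only one logarithm in our proof, because the two inputs of an $\wedge$-gate may have large approximators at the same time.
\bigskip

\noindent {\bf Large cliques.} Is the factor $e^{k}$ in Theorem \ref{t:iform} necessary? It matters when $k$ is linear in $n$, where removing it would determine the base of the exponential.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$. A graph on $[n]$ is given by variables $x_e$, one for each pair $e\subseteq [n]$. A monotone circuit is built from these variables by binary $\wedge$-gates and $\vee$-gates. Constants can be eliminated from a circuit for a nonconstant function at no cost, so we do not allow them. A formula is a circuit whose underlying graph is a tree, and its size is the number of its leaves.

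Throughout, $n\ge k\ge 3$ and $q:=k-1$. For a $k$-set $\Delta\subseteq [n]$, the graph $K_\Delta$ consists of all edges inside $\Delta$. For a coloring $c:[n]\to [q]$, the graph $G_c$ consists of all edges whose endpoints have different colors. We denote by $\bm c$ a uniformly random coloring and by $\bm c_T$ its restriction to $T\subseteq [n]$. The notation $O_k(\cdot)$ hides constants depending only on $k$.

\begin{definition}[Sound circuit]
A monotone circuit is sound if it rejects $G_c$ for every $c:[n]\to[q]$. It accepts a $k$-set $\Delta$ if it accepts $K_\Delta$.
\end{definition}

A monotone circuit for $\Clique_{n,k}$ is sound and accepts all $\binom nk$ $k$-sets. We will bound the number of $k$-sets accepted by any small sound circuit.

\section{Formulas}\label{s:form}

\begin{theorem}\label{t:form}
A sound monotone formula with $L$ leaves accepts at most $ke^{k-1}L$ $k$-sets.
\end{theorem}

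We first define the weights. For $S\subseteq [n]$ with $|S|\le q$, let
$$P_S(c):=\begin{cases}\dfrac{q^{|S|}}{q(q-1)\cdots(q-|S|+1)} & \text{if $c$ is injective on $S$},\\[2mm] 0 &\text{otherwise.}\end{cases}$$
In particular, $P_\emptyset=1$. The function $P_S$ is the density of a uniformly random injection $S\to[q]$ with respect to the uniform distribution. A restriction of a uniform injection is a uniform injection, so for every $T\subseteq[n]$,
\begin{equation}\label{e:marg}
\E[P_S(\bm c)\mid \bm c_T]=P_{S\cap T}(\bm c).
\end{equation}
For a $k$-set $\Delta$, put
$$W_\Delta:=\sum_{S\subsetneq \Delta}(-1)^{k-1-|S|}P_S.$$
All expectations in this section are over $\bm c$.

\begin{lemma}\label{l:weights}
For each $k$-set $\Delta$,
\begin{itemize}
\item[1.] $\E[W_\Delta\mid \bm c_T]=P_T$ for every $T\subsetneq\Delta$. In particular, $\E[W_\Delta]=1$.
\item[2.] $\E[W_\Delta^2]\le ke^{k-1}$.
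\end{itemize}
\end{lemma}

\proof Item 1: By (\ref{e:marg}), $\E[W_\Delta\mid\bm c_T]$ is a linear combination of the functions $P_R$ with $R\subseteq T$. The coefficient of $P_R$ is the sum of $(-1)^{k-1-|S|}$ over all $S\subsetneq\Delta$ with $S\cap T=R$. Since $\Delta\setminus T\ne\emptyset$, this sum would vanish if we allowed $S=\Delta$. The omitted term affects only $R=T$, and its value is $-1$. So the coefficient is $1$ for $R=T$ and $0$ otherwise.
\medskip

Item 2: Write $\Delta=\{u_1,\dots,u_k\}$ and let $E_i$ be the operator which averages over the color of $u_i$. The $E_i$ are commuting orthogonal projections. Therefore the identity is the sum of the mutually orthogonal projections
$$E_i\prod_{j<i}(I-E_j)\quad (i\in[k])\qquad\text{and}\qquad \prod_{j\le k}(I-E_j).$$
The last of these annihilates $W_\Delta$, because each $P_S$ with $S\subsetneq\Delta$ is fixed by some $E_j$. Using Item 1,
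$$\E[W_\Delta^2]\le\sum_{i=1}^k\E\big[(E_iW_\Delta)^2\big]=\sum_{i=1}^k\E\big[P_{\Delta\setminus\{u_i\}}^2\big]=k\,\frac{q^q}{q!}\le ke^{q}.$$
\qed
\bigskip

For an edge $e$, let $M_e$ be the indicator of the event that $e$ is monochromatic. Set $V:=\E[M_eW_\Delta^2]$ for $e\subseteq\Delta$. By symmetry $V$ does not depend on $e$ or $\Delta$, and by Lemma \ref{l:weights}, $V\le ke^{k-1}$.

\begin{lemma}[Weight of a rectangle]\label{l:rect}
Let $e$ be an edge, $\cal A$ a family of $k$-sets containing $e$, and $\cal B$ a set of colorings under which $e$ is monochromatic. Then
$$\sum_{\Delta\in{\cal A}}\E\Big[{\bf 1}_{\cal B}\cdot\big(W_\Delta-\tfrac12\big)\Big]\le \frac V2.$$
\end{lemma}

\proof Assume that $a:=|{\cal A}|\ge 1$. Let $\Delta,\Delta'\in{\cal A}$ be distinct and put $T:=\Delta\cap\Delta'$. Then $T$ contains $e$ and is a proper subset of both. Given $\bm c_T$, the value of $M_e$ is fixed and the variables $W_\Delta$ and $W_{\Delta'}$ are independent. By Item 1 of Lemma \ref{l:weights},
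$$\E[M_eW_\Delta W_{\Delta'}]=\E[M_eP_T^2]=0,$$
since a coloring which is constant on $e$ is not injective on $T$. Thus $Z:=\sum_{\Delta\in{\cal A}}W_\Delta$ satisfies $\E[M_eZ^2]=aV$.

Every real $z$ satisfies $z-a/2\le z^2/(2a)$, and ${\bf 1}_{\cal B}\le M_e$. Hence
$$\E\big[{\bf 1}_{\cal B}\cdot(Z-a/2)\big]\le\frac{\E[M_eZ^2]}{2a}=\frac V2.$$
\qed
\bigskip

\noindent{\em Proof of Theorem \ref{t:form}.} Let $\cal U$ be the family of accepted $k$-sets. Given $\Delta\in{\cal U}$ and a coloring $c$, walk from the output to a leaf as follows. At an $\vee$-gate, move to the first input accepting $K_\Delta$. At an $\wedge$-gate, move to the first input rejecting $G_c$. Each visited node accepts $K_\Delta$ and rejects $G_c$, so the walk is well defined. It ends at a leaf $x_e$ such that $e\subseteq\Delta$ and $e$ is monochromatic.

Each leaf has a unique path from the output, and each move depends only on $\Delta$ or only on $c$. Therefore the pairs reaching a given leaf form a rectangle ${\cal A}\times{\cal B}$ as in Lemma \ref{l:rect}. These $L$ rectangles, some possibly empty, partition ${\cal U}\times[q]^n$. Summing over them,
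$$\frac{|{\cal U}|}2=\sum_{\Delta\in{\cal U}}\E\big[W_\Delta-\tfrac12\big]\le \frac{LV}2 .$$
So $|{\cal U}|\le LV\le ke^{k-1}L$. \qed
\bigskip

Theorem \ref{t:iform} follows. We record two further consequences.

\begin{corollary}[Arbitrary host graphs]\label{c:host}
Let $H$ be a graph with $N\ge 1$ cliques of size $k$. The monotone formula size of deciding whether a subgraph of $H$ contains a $k$-clique is between $N/(ke^{k-1})$ and $\binom k2N$.
\end{corollary}

\proof A formula for this function, viewed as a formula on all graphs with the vertex set of $H$, is sound and accepts the $N$ cliques of $H$. The upper bound is the obvious DNF. \qed

\begin{corollary}[Depth]
The monotone depth of $\Clique_{n,k}$ is between $\log_2\binom nk-O(k)$ and $\log_2\binom nk+O(\log k)$.
\end{corollary}

\proof A circuit of depth $d$ unfolds into a formula with at most $2^d$ leaves. For the upper bound, compute the DNF by balanced trees. \qed
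\bigskip

\noindent {\bf Triangles.} For $k=3$ the weight $W_\Delta$ is $-2$ if $\Delta$ is monochromatic and $2$ otherwise. Thus $V=2$, and the proof gives $L\ge\frac12\binom n3$. On the other hand, the formula $\bigvee_{u<v<n}\big(x_{uv}\wedge\bigvee_{w>v}(x_{uw}\wedge x_{vw})\big)$ has $2\binom n3+\binom{n-1}2$ leaves.

\section{Circuits}\label{s:circ}

\begin{theorem}\label{t:circ}
A sound monotone circuit with $s$ $\wedge$-gates accepts $O_k(s(\log n)^{k-1})$ $k$-sets.
\end{theorem}

A circuit without $\wedge$-gates is not sound, and there are fewer than $n^k$ $k$-sets. So we may assume that $1\le s\le n^k$. We may also assume that $n$ is large in terms of $k$, in particular that $n\ge 4k$. Set
$$r:=\big\lceil (2k+2)\,q^q\ln(kn)\big\rceil=O_k(\log n).$$

\subsection{Terms and sunflowers}

A {\em term} is a partial map $\tau$ from $[n]$ to $[q]$ defined on at most $q$ vertices. Its size is $|\dom\tau|$. We identify maps with their graphs, so $\tau\subseteq c$ means that the coloring $c$ extends $\tau$. A term is {\em over} $U$ if $\dom\tau\subseteq U$. There are at most $(1+qn)^q\le(kn)^k$ terms.

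For $p\ge 2$, terms $\tau_1,\dots,\tau_p$ form a {\em $p$-sunflower with core $\kappa$} if each $\tau_i$ extends $\kappa$ and the sets $\dom\tau_i\setminus\dom\kappa$ are nonempty and pairwise disjoint. We need the following variant of the Erd\H{o}s--Rado lemma.

\begin{lemma}\label{l:er}
Let $\cal S$ be a set of terms, each extending a fixed term $\kappa$ by exactly $b$ vertices. If $\cal S$ contains no $p$-sunflower, then $|{\cal S}|\le b!\,(qp)^b$.
\end{lemma}

\proof The case $b=0$ is trivial. For $b\ge1$, take a maximal set of members whose domains are pairwise disjoint outside $\dom\kappa$. It has fewer than $p$ members, so their domains cover fewer than $bp$ vertices outside $\dom\kappa$. Every member of $\cal S$ colors one of these vertices. Hence $\cal S$ is a union of at most $bpq$ sets, each extending a one-vertex extension of $\kappa$ by $b-1$ vertices. Apply induction. \qed

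\begin{definition}[Closed family]
A family of terms over $U$ is closed if it contains all extensions over $U$ of its members, and the core of each of its $r$-sunflowers.
\end{definition}

The minimal terms of a closed family contain no $r$-sunflower, since its core would be a smaller member.

The {\em closure} of a family over $U$ is computed as follows. First add all extensions over $U$. Then, as long as there is an $r$-sunflower whose core is missing, take the first one in some fixed order and add its core together with the extensions of the core. Such a step is a {\em plucking}. Each plucking adds a term, so there are at most $(kn)^k$ of them.

\subsection{Approximators which change in time}

Fix a sound circuit with $s$ $\wedge$-gates. Each input of an $\wedge$-gate, and also the output, is a disjunction of variables and preceding $\wedge$-gates, possibly with a single disjunct. We call these $2s+1$ disjunctions {\em sums}. A {\em node} is a variable, an $\wedge$-gate or a sum.

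Let $m:=\lfloor n/2\rfloor$, and let $\bm v_1,\dots,\bm v_m$ be a uniformly random sequence of distinct vertices, independent of $\bm c$. The {\em history} at time $t\in\{0,\dots,m\}$ and the set of hidden vertices are
$$\bm H_t:=\big(\bm v_i,\bm c(\bm v_i)\big)_{i\le t},\qquad \bm U_t:=[n]\setminus\{\bm v_1,\dots,\bm v_t\}.$$
Given $\bm H_t$, the colors on $\bm U_t$ are independent and uniform. Also, given $\bm H_t$, the set $\bm U_m$ is a uniformly random subset of $\bm U_t$ of size $n-m\ge n/2$. Hence each set $D\subseteq \bm U_t$ with $|D|\le k$ satisfies
\begin{equation}\label{e:survive}
\Pr[D\subseteq \bm U_m\mid \bm H_t]\ge\Big(\frac{n/2-k}{n}\Big)^k\ge 4^{-k}.
\end{equation}

\begin{definition}[Approximators]\label{d:approx}
For each node $g$ and time $t$ we define a family $\F_g(t)$ of terms over $\bm U_t$. The definition is by induction on $t$ and, for fixed $t$, along the circuit.
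\begin{itemize}
\item[1.] For a variable $x_e$, it consists of the terms over $\bm U_t$ which color both endpoints of $e$, with different colors.
\item[2.] For an $\wedge$-gate $g=h_1\wedge h_2$, it is $\F_{h_1}(t)\cap\F_{h_2}(t)$.
\item[3.] For a sum $h$, it is the closure over $\bm U_t$ of the union of $\F_g(t)$, over all disjuncts $g$ of $h$, and of the inherited terms. There are no inherited terms at time $0$. For $t\ge1$ they are
\begin{itemize}
\item[(a)] the terms $\tau\in\F_h(t-1)$ with $\bm v_t\notin\dom\tau$;
\item[(b)] the terms obtained by deleting $\bm v_t$ from a term $\tau\in\F_h(t-1)$ which gives $\bm v_t$ the color $\bm c(\bm v_t)$.
\end{itemize}
\end{itemize}
\end{definition}

All families and all pluckings at time $t$ are determined by $\bm H_t$. The first lemma says that the approximators are correct on $G_{\bm c}$, although they depend on $\bm c$.

\begin{lemma}[Errors on colorings]\label{l:sound}
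With probability at least $1-1/(kn)$ the following holds for all nodes $g$ and times $t$: if $\bm c$ extends a term of $\F_g(t)$, then $g$ accepts $G_{\bm c}$.
\end{lemma}

\proof Say that a plucking {\em fails} if $\bm c$ extends its core but none of its $r$ terms. Consider a plucking at time $t$ and condition on $\bm H_t$. Outside the core its terms have disjoint domains, which lie in $\bm U_t$ and have size at most $q$. So it fails with probability at most $(1-q^{-q})^r\le (kn)^{-2k-2}$. The total number of pluckings is at most $(2s+1)(m+1)(kn)^k\le(kn)^{2k+1}$. Hence no plucking fails with probability at least $1-1/(kn)$.

In that case the statement follows by induction along Definition \ref{d:approx}. It is immediate for variables and is preserved by intersections, unions, extensions and pluckings. If $\bm c$ extends an inherited term, it also extends the term of $\F_h(t-1)$ from which that term came. \qed
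\bigskip

For a sum $h$ and $a\in[q]$, let $N_{h,a}(t)$ be the number of minimal terms of size $a$ in $\F_h(t)$. Lemma \ref{l:er} gives $N_{h,a}(t)=O_k(r^a)$ at all times. On average we can save a factor of $r$.

\begin{lemma}[Time average]\label{l:time}
For each sum $h$ and each $a\in[q]$,
$$\frac1m\sum_{t=0}^{m-1}\E[N_{h,a}(t)]=O_k(r^{a-1}).$$
\end{lemma}

\proof For $t<m$, take the minimal terms of size $a$ in $\F_h(t)$ which give $\bm v_{t+1}$ the color $\bm c(\bm v_{t+1})$, and delete $\bm v_{t+1}$ from them. Let $B_t$ be the resulting set of terms of size $a-1$. Distinct terms give distinct results. By minimality and by rule 3(b),
\begin{equation}\label{e:new}
B_t\cap\F_h(t)=\emptyset\qquad\text{and}\qquad B_t\subseteq\F_h(t+1).
\end{equation}
Given $\bm H_t$, the pair $(\bm v_{t+1},\bm c(\bm v_{t+1}))$ is uniform in $\bm U_t\times[q]$. Therefore
$$\E\big[|B_t|\ \big|\ \bm H_t\big]=\frac{a\,N_{h,a}(t)}{q\,|\bm U_t|}\ge\frac{N_{h,a}(t)}{qn}.$$
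Let $B_t^*$ consist of the terms of $B_t$ which are over $\bm U_m$. Since $B_t$ is determined by $\bm H_{t+1}$, inequality (\ref{e:survive}) yields
\begin{equation}\label{e:rate}
\E|B_t^*|\ge 4^{-k}\,\E|B_t|\ge\frac{\E[N_{h,a}(t)]}{4^kqn}.
\end{equation}

\begin{claim}\label{cl:total}
For every outcome, $\sum_{t<m}|B_t^*|\le(a-1)!\,(2qr)^{a-1}$.
\end{claim}

To prove the claim, note that by rule 3(a) a term over $\bm U_m$ never leaves the approximator of $h$ once it has entered it. Together with (\ref{e:new}) this gives
\begin{equation}\label{e:old}
B_{t'}^*\subseteq\F_h(t)\qquad\text{whenever }t'<t.
\end{equation}
By (\ref{e:new}) and (\ref{e:old}), the sets $B_t^*$ are pairwise disjoint. By Lemma \ref{l:er}, it now suffices to show that their union contains no $2r$-sunflower.

Suppose that it contains one, with core $\kappa$. Let $t$ be the largest index for which $B_t^*$ contains a member $\beta$ of this sunflower. Fewer than $r$ members lie in $B_t^*$. Otherwise, restoring $\bm v_{t+1}$ in them would give an $r$-sunflower of minimal terms of $\F_h(t)$. So at least $r$ members come from earlier times, and by (\ref{e:old}) they lie in $\F_h(t)$. This family is closed, so it contains $\kappa$, and hence also the extension $\beta$ of $\kappa$. This contradicts (\ref{e:new}), and the claim follows.
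\smallskip

Summing (\ref{e:rate}) over $t$ and applying Claim \ref{cl:total}, we get $\sum_{t<m}\E[N_{h,a}(t)]=O_k(nr^{a-1})$. As $m\ge n/3$, the lemma follows. \qed

\subsection{Errors on cliques}

\begin{definition}[Lost sets]
Let $g=h_1\wedge h_2$ be an $\wedge$-gate. A $k$-set $\Delta\subseteq\bm U_t$ is lost at $g$ at time $t$ if it is a union of domains of terms, each of which is minimal in $\F_{h_1}(t)$ or in $\F_{h_2}(t)$.
\end{definition}

\begin{lemma}\label{l:lost}
The number of $k$-sets lost at $g=h_1\wedge h_2$ at time $t$ is
$$O_k\Big(\sum_{a=1}^{q}\big(N_{h_1,a}(t)+N_{h_2,a}(t)\big)\,r^{k-a}\Big).$$
\end{lemma}

\proof A lost set can be written as $\dom\tau_1\cup\dots\cup\dom\tau_j$, where each $\tau_i$ is a minimal term of one of the two families and contributes $b_i\ge1$ new vertices. The numbers $b_i$ sum to $k$, so there are $O_k(1)$ choices for them. Fix these numbers and put $a:=b_1$.

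There are at most $N_{h_1,a}(t)+N_{h_2,a}(t)$ choices for $\tau_1$. Suppose that $\tau_1,\dots,\tau_{i-1}$ are chosen, and let $D$ be the union of their domains. There are two choices for the family of $\tau_i$ and at most $k^k$ choices for the restriction of $\tau_i$ to $D$. By Lemma \ref{l:er}, there are then at most $b_i!\,(qr)^{b_i}$ choices for $\tau_i$. Multiplying and using $b_2+\dots+b_j=k-a$ gives the bound. \qed
\bigskip

Say that a family {\em covers} a set $K$ of $q$ vertices if it contains all bijections $K\to[q]$.

\begin{lemma}\label{l:alive}
Suppose that a $k$-set $\Delta\subseteq\bm U_t$ is not lost at any $\wedge$-gate at time $t$. Then for each node $g$ accepting $K_\Delta$ there is $v\in\Delta$ such that $\F_g(t)$ covers $\Delta\setminus\{v\}$.
\end{lemma}

\proof We use induction along the circuit. If $g=x_e$, then $e\subseteq\Delta$, and any $v\in\Delta\setminus e$ works. If $g$ is a sum, one of its disjuncts accepts $K_\Delta$, and $\F_g(t)$ contains the family of that disjunct.

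Let $g=h_1\wedge h_2$. By induction, $\F_{h_i}(t)$ covers $\Delta\setminus\{u_i\}$ for some $u_i\in\Delta$. Since $\Delta$ is not lost at $g$, there is a vertex $v\in\Delta$ which occurs in no minimal term over $\Delta$ of either family. Let $\rho:\Delta\setminus\{v\}\to[q]$ be a bijection and let $i\in\{1,2\}$. We show that $\rho\in\F_{h_i}(t)$.

This is clear if $u_i=v$. Otherwise, obtain $\rho'$ from $\rho$ by deleting $u_i$ and giving its color to $v$. Then $\rho'$ is a bijection on $\Delta\setminus\{u_i\}$, so it belongs to $\F_{h_i}(t)$ and extends a minimal term $\tau$ of this family. The domain of $\tau$ avoids $u_i$, and it avoids $v$ by the choice of $v$. Thus $\tau\subseteq\rho$, and so $\rho\in\F_{h_i}(t)$. \qed
\bigskip

\noindent{\em Proof of Theorem \ref{t:circ}.} Let $\cal U$ be the family of accepted $k$-sets. Choose a time $\bm t$ uniformly from $\{0,\dots,m-1\}$, independently of everything else. Let $\bm\Lambda$ be the number of $k$-sets lost at some $\wedge$-gate at time $\bm t$. By Lemmas \ref{l:time} and \ref{l:lost},
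\begin{equation}\label{e:lambda}
\E[\bm\Lambda]=O_k(s\,r^{k-1}).
\end{equation}

Let $\cal E$ be the event that some $\Delta\in{\cal U}$ is contained in $\bm U_{\bm t}$ and is not lost at any $\wedge$-gate at time $\bm t$. This event is determined by $(\bm t,\bm H_{\bm t})$. When it occurs, Lemma \ref{l:alive} provides a $q$-set $K\subseteq\bm U_{\bm t}$ covered by the approximator of the output. We choose $K$ as a function of $(\bm t,\bm H_{\bm t})$.

Conditioned on $(\bm t,\bm H_{\bm t})$, the coloring $\bm c$ is injective on $K$ with probability $q!/q^q\ge e^{-q}$. In that case $\bm c$ extends a term in the approximator of the output. But the circuit is sound and rejects $G_{\bm c}$, so the conclusion of Lemma \ref{l:sound} fails. Therefore
$$\Pr[{\cal E}]\le \frac{e^q}{kn}.$$

The number of members of $\cal U$ inside $\bm U_{\bm t}$ is at most $\bm\Lambda+|{\cal U}|\cdot{\bf 1}_{\cal E}$. By (\ref{e:survive}) at time $0$, its expectation is at least $4^{-k}|{\cal U}|$. Hence
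$$\Big(4^{-k}-\frac{e^q}{kn}\Big)|{\cal U}|\le\E[\bm\Lambda].$$
For large $n$, this inequality and (\ref{e:lambda}) give $|{\cal U}|=O_k(s(\log n)^{k-1})$. \qed
\bigskip

A circuit for $\Clique_{n,k}$ accepts $\binom nk$ $k$-sets, so Theorem \ref{t:icirc} follows. As in Corollary \ref{c:host}, the bound applies to any host graph on $n$ vertices with $N\ge1$ cliques of size $k$, where it gives $\Omega_k(N/(\log n)^{k-1})$ $\wedge$-gates.

\begin{thebibliography}{99}
\small
\bibitem{AB} N. Alon and R. B. Boppana. The monotone circuit complexity of Boolean functions. {\em Combinatorica} 7, 1987.
\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu and J. Zhang. Improved bounds for the sunflower lemma. {\em Annals of Mathematics} 194, 2021.
\bibitem{CKR} B. P. Cavalar, M. Kumar and B. Rossman. Monotone circuit lower bounds from robust sunflowers. {\em Algorithmica} 84, 2022.
\bibitem{CLSS} T. Choudhury, N. Limaye, K. Sreenivasaiah and S. Srinivasan. New and improved concrete lower bounds for orthogonal vectors. arXiv:2607.23799, 2026.
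\bibitem{DMR} S. Dantchev, B. Martin and M. Rhodes. Tight rank lower bounds for the Sherali--Adams proof system. {\em Theoretical Computer Science} 410, 2009.
\bibitem{dRV} S. F. de Rezende and M. Vinyals. Lifting with colourful sunflowers. {\em CCC}, 2025.
\bibitem{ER} P. Erd\H{o}s and R. Rado. Intersection theorems for systems of sets. {\em Journal of the London Mathematical Society} 35, 1960.
\bibitem{GJW} M. G\"o\"os, R. Jain and T. Watson. Extension complexity of independent set polytopes. {\em SIAM Journal on Computing} 47, 2018.
\bibitem{H} W. Hoeffding. A class of statistics with asymptotically normal distribution. {\em Annals of Mathematical Statistics} 19, 1948.
\bibitem{JK} R. Jain and H. Klauck. The partition bound for classical communication complexity and query complexity. {\em CCC}, 2010.
\bibitem{KKN} M. Karchmer, E. Kushilevitz and N. Nisan. Fractional covers and communication complexity. {\em SIAM Journal on Discrete Mathematics} 8, 1995.
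\bibitem{KW} M. Karchmer and A. Wigderson. Monotone circuits for connectivity require super-logarithmic depth. {\em SIAM Journal on Discrete Mathematics} 3, 1990.
\bibitem{PP} J. Park and H. T. Pham. A proof of the Kahn--Kalai conjecture. {\em Journal of the American Mathematical Society} 37, 2024.
\bibitem{PR} T. Pitassi and R. Robere. Lifting Nullstellensatz to monotone span programs over any field. {\em STOC}, 2018.
\bibitem{RW} R. Raz and A. Wigderson. Monotone circuits for matching require linear depth. {\em Journal of the ACM} 39, 1992.
\bibitem{R85} A. A. Razborov. Lower bounds on the monotone complexity of some Boolean functions. {\em Doklady Akademii Nauk SSSR} 281, 1985.
\bibitem{Ros} B. Rossman. The monotone complexity of $k$-clique on random graphs. {\em SIAM Journal on Computing} 43, 2014.
\end{thebibliography}

\end{document}
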